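\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\rr}[1]{\mathbf R^{#1}}
\newcommand{\cc}[1]{\mathbf C^{#1}}
\newcommand{\hr}[1]{{}^*\mathbf R^{#1}}
\newcommand{\hc}[1]{{}^*\mathbf C^{#1}}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\st}{\operatorname{st}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\opaw}{\operatorname{Op}_{\mathfrak V}^{\operatorname{aw}}}
\newcommand{\ep}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\title[Anti-Wick operators and polynomial modules]
{Anti-Wick operators and polynomial modules in spaces of power series
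expansions, and the conjectures of Shapiro and Arveson--Douglas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the orthogonal projection of the Bargmann space onto the closure
of an arbitrary module of vector-valued polynomials. We prove that it is
continuous on the Bargmann images of the Pilipovi\'c spaces of order
$s\ge\flat_1$ and on their duals, and that this range is sharp. As a
consequence, the anti-Wick operator $F\mapsto P^*(\partial)(PF)$ is bijective
on the space of entire functions for every polynomial $P\neq0$, as conjectured
by H.~S.~Shapiro. We also estimate the Wick symbol of the projection, and
deduce the Arveson--Douglas conjecture for all graded submodules.
\end{abstract}

\maketitle

\section{Introduction}

The Bargmann transform turns the creation and annihilation operators into
$z_j$ and $\partial_j$. They act in the Hilbert space $A^2$ of entire
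functions on $\cc d$ which are square integrable with respect to
$d\mu(z)=\pi^{-d}e^{-|z|^2}d\lambda(z)$. An operator on this side may be
described by its kernel $K(z,w)$ with respect to $d\mu$, or by its Wick symbol
$e^{-(z,w)}K(z,w)$. Of special interest are the anti-Wick operators
\[
\opaw(a)F(z)=\int_{\cc d}a(w,w)F(w)e^{(z,w)}\,d\mu(w)
\]
of Berezin \cite{Be}, which are positive as soon as $a(w,w)\ge0$.

In \cite{To2}, Toft characterized the kernels and Wick symbols of the
continuous operators on the spaces of power series expansions
\begin{equation}\label{Eq:Spaces}
\cA_{0,s},\quad\cA_s,\quad\cA_s'\quad\text{and}\quad\cA_{0,s}',
\end{equation}
the Bargmann images of the Pilipovi\'c spaces and their duals. He also showed
that large classes of such operators are anti-Wick operators. The scale
\eqref{Eq:Spaces} contains the space $\cA_{\flat_1}$ of functions of
exponential type, and the space $A=\cA_{\flat_1}'$ of all entire functions.

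The main use of positivity is to solve equations, and we ask whether it serves
this purpose in the spaces \eqref{Eq:Spaces}. For spaces close to $A^2$ there
are results of this kind, such as the lifting theorems in \cite{GrTo}. In $A$,
however, the energy $(\opaw(a)F,F)_{A^2}$ has no meaning.

The simplest case of the question is an old problem. Let $P\neq0$ be a
polynomial, let $P^*$ be obtained by conjugating its coefficients, and let
$a(z,w)=P(z)\overline{P(w)}$. Then
\begin{equation}\label{Eq:FischerOp}
\opaw(a)F=P^*(\partial)(PF).
\end{equation}
Bijectivity of this operator on $A$ amounts to the statement that each entire
function has a unique decomposition $PQ+H$, with $Q$ and $H$ entire and
$P^*(\partial)H=0$. For homogeneous $P$, Fischer \cite{Fi} obtained such
decompositions of polynomials, and Shapiro \cite{Sh} obtained them for entire
functions. Shapiro conjectured in \cite{Sh} that homogeneity is not needed.
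The problem has its origin in the Hilbert space theory of Newman and Shapiro
\cite{NeSh}. It is equivalent to the corresponding problem for functions of
exponential type \cite{MeSt}. Special classes of polynomials are treated in
\cite{MeYg}, and related decompositions under growth restrictions in
\cite{AlRe}. To our knowledge, even the injectivity of \eqref{Eq:FischerOp} on
$A$ has been open.

\medspace

We prove the conjecture, together with its extension to arbitrary systems. Let
$M$ be any submodule of $\mathbf C[z]^m$, let $MA$ be the module which it
generates over $A$, and let $\Pi_M$ be the orthogonal projection onto the
closure of $M$ in $(A^2)^m$. We show that
\begin{equation}\label{Eq:IntroDec}
A^m=MA\oplus\{\,H\in A^m\,;\ P^*(\partial)H=0\text{ for every }P\in M\,\}.
\end{equation}
The corresponding projection extends $\Pi_M$. It is continuous on $\cA_s$ and
$\cA_s'$ when $s\ge\flat_1$, and on $\cA_{0,s}$ and $\cA_{0,s}'$ when
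$s>\flat_1$ (see Theorem \ref{Thm:Main}). In the same ranges, $\opaw(a)$ is a
homeomorphism whenever $a\neq0$ is a polynomial which is positive
semi-definite as a kernel (see Theorem \ref{Thm:AntiWick}). Both assertions
fail for all smaller $s$. By \eqref{Eq:IntroDec}, an analytic function on an
algebraic variety has exactly one entire extension which solves the system of
differential equations associated with the variety.

We then prove that the Wick symbol $a_M$ of $\Pi_M$ obeys
\begin{equation}\label{Eq:IntroWick}
|a_M(z,w)|\le C_Ne^{\frac12|z-w|^2-N|z-w|}\quad\text{for every }N>0
\end{equation}
(see Theorem \ref{Thm:Wick}). This settles a second problem. Suppose that $M$
is graded, and let $T_1,\dots,T_d$ be the compressions of the coordinate
multiplications to the orthogonal complement of $M$ in the Drury--Arveson
space. Arveson \cite{Ar} conjectured that $[T_j^*,T_k]$ belongs to the
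Schatten class $\mathcal I_p$ for $p>d$. Douglas \cite{Do} proposed the
sharper statement
\begin{equation}\label{Eq:IntroAD}
[T_j^*,T_k]\in\mathcal I_p\quad\text{for}\quad p>\dim(\mathbf C[z]^m/M).
\end{equation}
Earlier results cover monomial modules \cite{Ar}, principal ideals and ideals
in at most three variables \cite{GuWa}, modules with stable division
\cite{Sha}, and varieties which satisfy smoothness conditions
\cite{DoTaYu,EnEs}. We are not aware of an earlier proof that the commutators
are always compact. We deduce \eqref{Eq:IntroAD} from \eqref{Eq:IntroWick} for
every graded $M$ (see Theorem \ref{Thm:AD}).

\medspace

The proof of \eqref{Eq:IntroDec} is an induction on $d$. Suppose that $g$ is
of exponential type but that $f=\Pi_Mg$ is not. Near suitable distant points
$p$, the function $f$ then behaves like $e^{(z,q)}$ with $q$ large. The
relation $f\in MA$ involves the shape of $M$ near $p$, while the differential
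equations for $g-f$ involve the shape of $M$ near $q$. In general these shapes
are different, and then positivity is lost. The central step is a maximum
principle, Theorem \ref{Thm:Max}, which provides $p$ and $q$ that no
semi-algebraic set can separate. The two shapes then agree, and in the limit
we get a counterexample to \eqref{Eq:IntroDec} in $d-1$ variables.

Several ingredients are borrowed. Localizations at infinity of a single
polynomial come from H\"ormander's theory \cite[Section 10.2]{Ho2}. Our
treatment of limits of modules follows Douady's use of flatness and privileged
neighbourhoods \cite{Dou}. The proof of \eqref{Eq:IntroWick} is an instance of
the limit operator method (cf.\ \cite{FuHa}). The maximum principle is
inspired by Wiman--Valiron theory and by smooth variational principles
\cite{BoPr}. It also uses the idea, central in \cite{Ha}, that a definable set
is almost translation invariant in balls which avoid sets of lower dimension.

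The material is arranged in the following way. Section \ref{sec1} contains
notation and the results which we quote. Localizations of modules are treated
in Section \ref{sec2}, and the maximum principle in Section \ref{sec3}. In
Section \ref{sec4} we prove \eqref{Eq:IntroDec} and the mapping properties,
and in Section \ref{sec5} we prove \eqref{Eq:IntroWick} and
\eqref{Eq:IntroAD}. Two lemmas on semi-algebraic functions are proved in
Appendix \ref{App:A}.

\section{Preliminaries}\label{sec1}

In this section we collect what is needed about power series expansions,
polynomial modules, hyperreal numbers and semi-algebraic sets.

\subsection{Spaces of power series expansions}\label{subsec1.1}

We refer to \cite{To1} and \cite[Appendix A]{To2} for the facts in this
subsection. We put $(z,w)=\sum z_j\overline w_j$ and write
$F=\sum c(F;\alpha)z^\alpha/\sqrt{\alpha!}$. Then
\begin{equation}\label{Eq:Pairing}
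(F,G)_{A^2}=\sum_\alpha c(F;\alpha)\overline{c(G;\alpha)}.
\end{equation}
The index $s$ is either a positive number or one of the symbols
$\flat_\sigma$, $\sigma>0$. The latter increase with $\sigma$, and are placed
after all numbers less than $\frac12$ and before $\frac12$. Let
\[
\vartheta_{r,s}(\alpha)=e^{r|\alpha|^{1/(2s)}}\quad(s\in\mathbf R_+),\qquad
\vartheta_{r,\flat_\sigma}(\alpha)=r^{|\alpha|}\alpha!^{1/(2\sigma)}.
\]
Then $F\in\cA_s$ ($F\in\cA_{0,s}$) means that
$c(F;\alpha)\vartheta_{r,s}(\alpha)$ is bounded for some (for every) $r>0$.
The space of polynomials is $\cA_0$. Duals are taken with respect to
\eqref{Eq:Pairing}, and $z_j$ and $\partial_j$ are adjoint to each other in
all these dualities.

For an entire function $F$, possibly vector-valued, let
\[
\tau_\theta(F)=\limsup_{|z|\to\infty}|z|^{-\theta}\log^+|F(z)|.
\]
If $\theta=2\sigma/(\sigma+1)$, then
\begin{equation}\label{Eq:Types}
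\begin{aligned}
\cA_{\flat_\sigma}&=\{F\in A\,;\ \tau_\theta(F)<\infty\},&\quad
\cA_{0,\flat_\sigma}&=\{F\in A\,;\ \tau_\theta(F)=0\},\\
\cA_{1/2}&=\{F\in A\,;\ \tau_2(F)<\tfrac12\},&\quad
\cA_{0,1/2}&=\{F\in A\,;\ \tau_2(F)=0\}.
\end{aligned}
\end{equation}

We call $V$ \emph{admissible} if $V=\cA_s$ with $s\ge\flat_1$, or
$V=\cA_{0,s}$ with $s>\flat_1$. Then
\[
\cA_{\flat_1}\hookrightarrow V\hookrightarrow A^2\hookrightarrow V'
\hookrightarrow\cA_{\flat_1}'=A,
\]
and $\cA_0$ is dense in each of these spaces. Both $V$ and $V'$ are
Fr\'echet--Schwartz spaces or strong duals of such spaces. Hence they are
reflexive, and the closed graph theorem applies to them. Except for $A$, each
of them is described by estimates $|F(z)|\lesssim e^{\kappa_r(|z|)}$ for some
or for every $r>0$. Here $\kappa_r(t)$ is $rt^\theta$ or
$\frac12t^2\pm rt^\theta$, with $\theta>0$ fixed.

\subsection{Polynomial modules}

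For $P\in\cA_0^m$ and $H\in A^m$ we put
$P^*(\partial)H=\sum_lP_l^*(\partial)H_l$. If $M\subseteq\cA_0^m$ is a
submodule and $V\subseteq A$, then $MV$ denotes the set of finite sums of
products $QP$ with $Q\in V$ and $P\in M$. We also put
\[
N_M=\{\,H\in A^m\,;\ P^*(\partial)H=0\text{ for every }P\in M\,\}.
\]
This is a closed and translation invariant subspace of $A^m$. We use the
following classical results.

\begin{prop}\label{Prop:Classical}
Let $M\subseteq\cA_0^m$ be a submodule. Then the following holds:
\begin{enumerate}
\item $MA$ is closed in $A^m$, and consists of those $F\in A^m$ which near
every point are combinations of elements of $M$ with analytic coefficients;

\item $MA\cap\cA_{\flat_1}^m=M\cA_{\flat_1}$;

\item let $G_0$ be a polynomial $m\times k$ matrix, let the columns of the
polynomial $k\times l$ matrix $H_0$ generate the relations between the columns
of $G_0$, and let $z_0\in\cc d$. Then $z_0$ is an interior point of a compact
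polycylinder $\Delta$ such that
\[
B^l\xrightarrow{H_0}B^k\xrightarrow{G_0}B^m
\]
is exact and $G_0$ has closed range. Here $B$ is the Banach algebra of
continuous functions on $\Delta$ which are analytic in the interior;

\item if $\cO$ is a valuation ring, then a finitely generated
$\cO[z_1,\dots,z_d]$-module without $\cO$-torsion is finitely presented.
\end{enumerate}
\end{prop}

Here (1) follows from Cartan's closure theorem and Theorem B, and (2) follows
from division with bounds, \cite[Theorem 7.6.11]{Ho1}. Assertion (3) is the
theorem on privileged neighbourhoods \cite[\S7]{Dou}, combined with the
flatness of analytic germs over polynomials. Assertion (4) is due to Nagata
and Raynaud--Gruson; see \cite{RaGr} and \cite[Tag 053E]{St}.

If $H\in(A^2)^m$, then
$(H,z^\alpha P)_{A^2}=\partial^\alpha P^*(\partial)H(0)$. Together with (1)
this gives
\begin{equation}\label{Eq:HilbertDec}
\Pi_Mg\in MA\quad\text{and}\quad g-\Pi_Mg\in N_M,\qquad g\in(A^2)^m.
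\end{equation}

\subsection{Hyperreal numbers and semi-algebraic sets}

Our limit procedures involve many scales at the same time, and are most easily
expressed in a nonstandard extension $\hr{}$ of $\mathbf R$ (see \cite{Go}).
Besides the transfer principle we use \emph{saturation}. We choose the
extension such that any family of at most $2^{\aleph_0}$ internal sets with
the finite intersection property has a common element.

An element $x$ is \emph{finite} if $|x|\le N$ for some $N\in\mathbf N$, and it
then has a standard part $\st x$. We write $x=o(y)$ or $x\ll y$ if
$N|x|\le|y|$ for every $N\in\mathbf N$, and $x\sim y$ if $x-y=o(y)$. An
internal function which is $o(1)$ at every point of an internal set is bounded
there by a single infinitesimal.

If an internal entire function $F$ is finite at all finite points, then
Cauchy's inequalities show that $\st F$ is entire and that
$\st(\partial^\alpha F(z))=(\partial^\alpha\st F)(\st z)$ for finite $z$. The
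same applies locally, in the interior of a polycylinder.

Semi-algebraic sets and functions are always standard, and are identified with
their extensions. There are $2^{\aleph_0}$ of them. The functions need not be
continuous. We use the basic facts on quantifier elimination, cell
decomposition, dimension and semi-algebraic choice in \cite{BoCoRo,Dr}. In
particular, $\dim(\overline X\setminus X)<\dim X$ for nonempty $X$. For
$p\in\hr n$, the set
\[
\mathbf R\langle p\rangle=\{\,h(p)\,;\ h\text{ semi-algebraic}\,\}
\]
is the real closure of the field $\mathbf R(p)$.

We write $p\equiv q$ if $p$ and $q$ belong to the same semi-algebraic sets.
Then $h(p)\mapsto h(q)$ is an isomorphism of ordered fields from
$\mathbf R\langle p\rangle$ to $\mathbf R\langle q\rangle$ which fixes
$\mathbf R$. It therefore preserves finiteness, standard parts and the
relations $\ll$ and $\sim$. We identify $\cc d$ with $\rr{2d}$, with the real
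scalar product $\scal zw=\operatorname{Re}(z,w)$.

\section{Localizations of polynomial modules}\label{sec2}

In this section we attach a module $M_p$ to each $p\in\hc d$, and show that
both relations in \eqref{Eq:HilbertDec} pass to these modules.

Let $\cO$ be the valuation ring of finite elements of $\hc{}$. Polynomials
over $\hc{}$ are understood to have standard degree.

\begin{defn}
Let $M\subseteq\cA_0^m$ be a submodule and let $p\in\hc d$. Let $L_p$ be the
set of finite linear combinations over $\hc{}$ of the polynomials
$P(p+\,\cdot\,)$, $P\in M$, and put $L_p^0=L_p\cap\cO[z]^m$. The
\emph{localization} of $M$ at $p$ is
\[
M_p=\{\,\st Q\,;\ Q\in L_p^0\,\}.
\]
\end{defn}

Since $L_p$ is a module over $\hc{}[z]$, the set $M_p$ is a submodule of
$\cA_0^m$.

\begin{lemma}\label{Lemma:Loc}
Let $p,q,y\in\hc d$. Then the following holds:
\begin{enumerate}
\item if $p\equiv q$, then $M_p=M_q$;
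\item if $y$ is finite, then $M_{p+y}=\{P(\,\cdot\,+\st y)\,;\ P\in M_p\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $Q\in\cA_0^m$ and $k\in\mathbf N$, let $h_{Q,k}(z)$ be the distance in
$(A^2)^m$ from $Q$ to $\{P(z+\,\cdot\,)\,;\ P\in M,\ \deg P\le k\}$. This is a
semi-algebraic function of $z$, and $Q\in M_p$ if and only if
$h_{Q,k}(p)=o(1)$ for some $k$. This gives (1). Translation by a finite $y$
maps $L_p^0$ onto $L_{p+y}^0$, which gives (2).
\end{proof}

\begin{prop}\label{Prop:Limit}
Let $g\in{}^*((A^2)^m)$, $f=\Pi_Mg$ and $c\in\hc{}$, and let $p,q\in\hc d$
satisfy $p\equiv q$. Suppose that for every finite $z$,
\[
F(z)=cf(p+z)e^{-(z,q)}\ \text{ is finite}\quad\text{and}\quad
cg(p+z)e^{-(z,q)}=o(1).
\]
Then $\st F\in M_pA\cap N_{M_p}$.
\end{prop}

\begin{proof}
Let $E(z)=c(f-g)(p+z)e^{-(z,q)}$. Then $\st E=\st F$. By
\eqref{Eq:HilbertDec} we have $P^*(\partial+\overline q)E=0$ for $P\in M$.
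Since $P^*(\partial+\overline q)=(P(q+\,\cdot\,))^*(\partial)$, it follows
that $Q^*(\partial)E=0$ for every $Q\in L_q^0$. Taking standard parts we get
$\st F\in N_{M_q}=N_{M_p}$.

It remains to prove that $\st F\in M_pA$. The module $\cO[z]^m/L_p^0$ has no
$\cO$-torsion. By Proposition \ref{Prop:Classical} (4), $L_p^0$ is therefore
generated by the columns of an $m\times k$ matrix $G$ over $\cO[z]$, with $k$
standard. The columns of $G_0=\st G$ generate $M_p$. Every element of $L_p$ is
a scalar multiple of an element of $L_p^0$. Hence \eqref{Eq:HilbertDec} shows
that $F=GQ$ for some internal entire $Q$. We have to find finite solutions $Q$
of this equation.

Let $H_0$ be as in Proposition \ref{Prop:Classical} (3). The columns of $GH_0$
belong to $L_p^0$ and have infinitesimal coefficients. They remain in $L_p^0$
after division by a suitable infinitesimal $\ep\neq0$. Thus $GH_0=\ep GH_1$
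for some matrix $H_1$ over $\cO[z]$. The matrix $H=H_0-\ep H_1$ satisfies
\[
GH=0\quad\text{and}\quad\st H=H_0.
\]

Fix $z_0\in\cc d$, and choose $\Delta$ and $B$ as in Proposition
\ref{Prop:Classical} (3). By the open mapping theorem there is a standard $C$
such that for every $Q\in B^k$ we can find $Y\in B^l$ with
\[
\|Y\|\le C\|Q\|\quad\text{and}\quad\|Q-H_0Y\|\le C\|G_0Q\|.
\]
By transfer this holds in ${}^*B$. Let $\beta$ be the infimum of $\|Q\|$ over
the internal set of all $Q\in{}^*B^k$ with $GQ=F$, and choose such a $Q$ with
$\|Q\|\le\beta+1$. Then $Q-HY$ is another solution, so that
\[
\beta\le\|Q-HY\|\le C\|F\|+o(\|Q\|)=C\|F\|+o(\beta+1).
\]
Since $\|F\|$ is finite, so are $\beta$ and $\|Q\|$. Hence $\st F=G_0\st Q$
near $z_0$, and the result follows from Proposition \ref{Prop:Classical} (1).
\end{proof}

\section{A maximum principle at infinity}\label{sec3}

In this section we prove the following result, which involves neither analytic
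functions nor modules. It says that a function of superlinear and at most
quadratic growth has an approximate supergradient $q$ near a point $p$, such
that $p$ and $q$ are semi-algebraically indistinguishable.

\begin{thm}\label{Thm:Max}
Let $u\in C(\rr n;\mathbf R)$ satisfy $u(x)-\frac12|x|^2\to-\infty$ as
$|x|\to\infty$. Let $1\le\theta\le2$ and
\[
0<\tau<\tau_0=\limsup_{|x|\to\infty}|x|^{-\theta}u(x),
\]
and suppose that $\tau_0=\infty$ if $\theta=1$. Then there are $x,p,q\in\hr n$
and $v\in\rr n\setminus0$ with the following properties:
\begin{enumerate}
\item $p$ is infinite, $p\equiv q$ and $x-p$ is finite;
\item $u(x)\ge(\tau-o(1))|p|^\theta$ and $u(x)\gg|q|$;
\item for every finite $y$, $u(x+y)-u(x)-\scal yq$ is bounded above by a
finite number;
\item for every $t\in\mathbf R$ there is an infinitesimal $y$ such that
$p+tv+y\equiv p$.
\end{enumerate}
\end{thm}

\subsection{Contractions}

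We need a refinement of the relation $\equiv$ which compares the sizes of
corresponding quantities.

\begin{defn}
Let $p,q\in\hr l$. We write $p\succeq q$ if $h(q)\le2h(p)$ for every
semi-algebraic function $h\ge1$ on $\rr l$.

A \emph{profile} of such a pair is an internal positive function $\varphi$ on
${}^*(0,\infty)$ such that $\varphi(t)$ is non-decreasing, $\varphi(t)/t$ is
non-increasing, and $\varphi(h(p))\sim h(q)$ for every semi-algebraic $h>0$.
\end{defn}

Suppose that $p\succeq q$. Taking $h$ equal to $1$ on a set and $3$ outside
it, we see that $p\equiv q$. Taking powers of $h$, we see that the factor $2$
may be replaced by $1+o(1)$. The relation is preserved when one semi-algebraic
map is applied to both $p$ and $q$. Furthermore, a profile is continuous, and
$t_1\sim t_2$ implies $\varphi(t_1)\sim\varphi(t_2)$.

\begin{lemma}\label{Lemma:Profile}
Let $p\succeq q$. Then the pair has a profile, and for any profile $\varphi$
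the following holds:
\begin{enumerate}
\item if $h(p_1)\sim h(p)$ and $h(q_1)\sim h(q)$ for every semi-algebraic $h$,
then $p_1\succeq q_1$, and $\varphi$ is a profile of this pair;
\item for every $t\in{}^*(0,\infty)$ there are $t_1\sim t$ and
$t_2\sim\varphi(t)$ such that $(p,t_1)\succeq(q,t_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=\mathbf R\langle p\rangle$, let $K_+$ be its set of positive elements,
and let $\iota$ be the map $h(p)\mapsto h(q)$. If $b\le c$ in $K_+$, then
\[
1\le\iota(c)/\iota(b)\le(1+o(1))c/b.
\]
Hence, for a finite set $E\subseteq K_+$, the function
\[
\varphi_E(t)=\min_{b\in E}\iota(b)\max(1,t/b)
\]
has the two monotonicity properties, and $\varphi_E(c)\sim\iota(c)$ for
$c\in E$. Saturation now gives a profile. Assertion (1) follows from the
remarks before the lemma.

We prove (2). If $t\sim b$ for some $b\in K_+$, then we take $t_1=b$ and
$t_2=\iota(b)$. Otherwise, since $\mathbf R\subseteq K$, we have $t\ll b$ or
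$t\gg b$ for each $b\in K_+$. Comparison with the real multiples of $b$ gives
$\varphi(t)\ll\iota(b)$ or $\varphi(t)\gg\iota(b)$, respectively. The fibre
over $p$ of a semi-algebraic set in $\rr{l+1}$ is a finite union of points and
intervals with end points in $K\cup\{\pm\infty\}$, and $\iota$ carries this
description to the fibre over $q$. It follows that
$(p,t)\equiv(q,\varphi(t))$.

Let $h\ge1$ be semi-algebraic and put $y=h(p,t)$. There is a non-trivial
relation $\sum c_{jk}t^jy^k=0$ with $c_{jk}\in K$. The largest term must have
the same order of magnitude as some other term. These two terms have different
$k$, since $K_+$ is closed under roots and $t$ is comparable with no element
of $K_+$. Hence
\[
y\sim b,\quad y\sim(t/b)^\kappa\ \text{ with }t\gg b,\quad\text{or}\quad
y\sim(b/t)^\kappa\ \text{ with }b\gg t,
\]
for some $b\in K_+$ and rational $\kappa>0$. The same relation holds between
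$h(q,\varphi(t))$, $\iota(b)$ and $\varphi(t)$. In the first case we have
$\iota(b)\le(1+o(1))b$, because $y\ge1$. In the other cases we use
$\iota(b)\sim\varphi(b)$, together with $\varphi(t)/\varphi(b)\le t/b$ and
$\varphi(b)/\varphi(t)\le b/t$, respectively. In all cases we obtain
$h(q,\varphi(t))\le(1+o(1))y$. Thus $(p,t)\succeq(q,\varphi(t))$.
\end{proof}

\subsection{Proof of the maximum principle}

\begin{proof}[Proof of Theorem \ref{Thm:Max}]
\emph{Step 1. A radial barrier.}
For $0<\tau_1<\tau_0$, $0<\ep<1$ and $\eta>0$, define $\psi$ by $\psi(0)=0$
and
\[
\psi'(t)=\min\big(t,\max(\theta\tau_1t^{\theta-1},\eta t^{1+\ep})\big).
\]
Since $\psi'(t)=t$ for large $t$, the function $u(x)-\psi(|x|)$ attains its
maximum at some point $x_0$. As $\eta\to0$, $\psi(t)$ tends to a limit which
is at most $\tau_1t^\theta$. Hence the maximum tends to $\infty$, and so does
$|x_0|$.

We use this by transfer, with $\ep$ infinitesimal. If $\theta>1$ we take
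$\tau_1=\tau$, and if $\theta=1$ we take $\tau_1$ infinite. We choose $\eta$
so small that the maximum is positive and $R_1=|x_0|$ is infinite. Then
$R_2=\psi'(R_1)$ is infinite and $R_2\le R_1$. Since $\psi'(t)/t^{1+\ep}$ is
non-increasing,
\begin{equation}\label{Eq:Radial}
\psi(t)\le\psi(R_1)+\frac{R_2}{2R_1}(t^2-R_1^2)+o(R_1R_2),
\qquad0\le t\le2R_1.
\end{equation}
Note that $\tau<\frac12$ if $\theta=2$. The definition of $\psi$, and
\eqref{Eq:Radial} with $t=0$, therefore give
\begin{equation}\label{Eq:Height}
u(x_0)\ge\psi(R_1)\ge(1-o(1))\max(\tau R_1^\theta,\tfrac12R_1R_2).
\end{equation}

\smallskip

\emph{Step 2. Configurations.}
A \emph{configuration} consists of $x,p,q\in\hr n$ and
$r,\rho\in{}^*(0,\infty)$ such that
\begin{gather}
(p,r)\succeq(q,\rho),\qquad1\ll r\le R_1,\qquad|x-p|\ll r,\label{Eq:C1}\\
u(x+y)\le u(x)+\scal yq+\frac\rho{2r}|y|^2+o(r\rho)\quad\text{for }|y|\le r,
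\label{Eq:C2}\\
|p|\sim R_1,\qquad|q|\sim R_2,\qquad u(x)\ge u(x_0)-o(R_1R_2).\label{Eq:C3}
\end{gather}
Semi-algebraic functions of one variable are eventually monotone, and so
$R_1\succeq R_2$. Let $e=\st(x_0/R_1)$. By \eqref{Eq:Radial}, the choice
$x=x_0$, $p=R_1e$, $q=R_2e$, $r=R_1$, $\rho=R_2$ is a configuration.

Every configuration can be shrunk, that is, $r$ can be replaced by some
$r_1\ll r$ while $x$, $p$ and $q$ are kept. To see this, let $\eta$ be an
infinitesimal which bounds $1/r$, $|x-p|/r$, and the error in \eqref{Eq:C2}
divided by $r\rho$. Let $\varphi$ be a profile of $(p,r)\succeq(q,\rho)$. We
have $\varphi(1/N)\sim1/N$ for every standard $N\ge1$. By saturation there is
an infinitesimal $t\ge\eta^{1/4}$ with $\varphi(t)\sim t$. Take $t_1$ and
$t_2$ from Lemma \ref{Lemma:Profile} (2). Then $(t_1r,t_2\rho)$ can replace
$(r,\rho)$.

We say that a semi-algebraic set $X\subseteq\rr n$ is \emph{far} from the
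configuration if $\dist(p,X)\gg r$. The requirements
\eqref{Eq:C1}--\eqref{Eq:C3}, and the requirement that all sets in a given
family be far, amount to at most $2^{\aleph_0}$ internal conditions. Hence,
given a chain of families of far sets, saturation yields a configuration from
which all sets in their union are far. By Zorn's lemma there is a
\emph{maximal} configuration, by which we mean one whose family of far sets is
maximal under inclusion. Since configurations can be shrunk, every maximal
configuration satisfies
\begin{equation}\label{Eq:Dich}
\dist(p,X)\gg r\quad\text{or}\quad\dist(p,X)\ll r
\end{equation}
for each semi-algebraic $X$.

Fix a maximal configuration. By \eqref{Eq:Dich} with $X=\{0\}$ we get
$r\ll|p|$, and then $\rho\ll|q|$. In particular all finite sets are far. Let
$k\ge1$ be the least dimension of a set $X$ which is not far. We may assume
that $X$ is closed. Apply to both $p$ and $q$ a semi-algebraic map which
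selects a nearest point in $X$. This moves $p$ by $o(r)$ and $q$ by $o(\rho)$,
and the result is a configuration with the same far sets. We may therefore
assume that $p\in X$.

Now Lemma \ref{Lemma:Graph} applies. After a standard orthogonal change of
coordinates we write $y=(y',y'')\in\rr k\times\rr{n-k}$, and $p$ and $q$ lie
on the graph $S$ of a semi-algebraic map $\Gamma$. The maps
\[
\gamma_1(b)=\Gamma(p'+b)-\Gamma(p'),\ |b|\le2r,\qquad
\gamma_2(b)=\Gamma(q'+b)-\Gamma(q'),\ |b|\le2\rho,
\]
are of class $C^2$ and satisfy
\begin{equation}\label{Eq:Flat}
D\gamma_1=o(1),\quad D^2\gamma_1=o(1/r),\quad
D\gamma_2=o(1),\quad D^2\gamma_2=o(1/\rho).
\end{equation}
Moreover, for every semi-algebraic $h$ and all $b$ in the respective balls,
\begin{equation}\label{Eq:Const}
h(p+(b,\gamma_1(b)))\sim h(p),\qquad h(q+(b,\gamma_2(b)))\sim h(q).
\end{equation}
If $k=n$, then all terms below which involve $y''$ or $\gamma_j$ are absent.

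\smallskip

\emph{Step 3. A barrier adapted to $S$.}
Let $\lambda=\rho/r$, and let $\varphi$ be a profile of
$(p,r)\succeq(q,\rho)$. For $0\le\delta\le1$ and $|y|\le r/2$ we put
\begin{align*}
\Psi(y)&=\max_{|b|\le2\rho}\Big(\scal{y'}b+\scal{y''}{\gamma_2(b)}
-\frac{|b|^2}{2(1+\delta)\lambda}\Big),\\
\chi(t)&=(1+\delta)\int_0^t\min(t_1,\varphi(t_1))\,dt_1,\qquad
\nu(y)=y''-\gamma_1(y'),\\
\Phi(y)&=\Psi(y)+\chi(|\nu(y)|).
\end{align*}
Since $\varphi(1)\sim1$, we have $\min(t,\varphi(t))\sim\varphi(t)$ for
$t\ge1$. Also $\varphi(cr)\sim c\rho$ for every real $c>0$. By monotonicity it
follows that $\min(t,\varphi(t))=\lambda t+o(\rho)$ for $0<t\le r$. Together
with \eqref{Eq:Flat} this gives
\[
\Phi(y)=\tfrac12(1+\delta)\lambda|y|^2+o(r\rho).
\]

Let $U(y)=u(p+y)-\scal yq-\Phi(y)$. By \eqref{Eq:C2} there is an infinitesimal
$\eta>0$, independent of $y$ and $\delta$, such that
\[
U(y)\le U(x-p)-\tfrac12\delta\lambda|y|^2+\eta r\rho,\qquad|y|\le r/2.
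\]
We fix $\delta=\sqrt\eta$. Then $U$ attains its maximum at a point $y_1$ with
$|y_1|\ll r$. Put $x_1=p+y_1$. From $U(y_1)\ge U(x-p)$ and \eqref{Eq:C3} we
obtain
\begin{equation}\label{Eq:Height2}
u(x_1)\ge u(x_0)-o(R_1R_2).
\end{equation}

Next we bound $\Phi$ from above by a quadratic polynomial. The expression
which is maximized in the definition of $\Psi$ has Hessian
$-\lambda^{-1}(I+o(1))$ with respect to $b$. Its maximum is attained at a
unique point $b(y)=\lambda y'+o(\rho)$, which is interior. By the implicit
function theorem and \eqref{Eq:Flat},
\[
\nabla\Psi(y)=\big(b(y),\gamma_2(b(y))\big),\qquad
D^2\Psi(y)=\lambda(I'+o(1)),
\]
where $I'$ is the projection onto the first $k$ coordinates. By
\eqref{Eq:Flat} we also have $D^2(\frac12|\nu|^2)=I-I'+o(1)$.

Let $t=|\nu(y_1)|$. Then $t\ll r$. Put $\lambda_1=\chi'(t)/t$ if $t>0$, and
$\lambda_1=1+\delta$ if $t=0$. The quotient of $\chi'$ by its argument is
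non-increasing and at most $1+\delta$. Hence
\[
(1-o(1))\lambda\le\lambda_1\le2\quad\text{and}\quad
\chi(|\nu|)\le\chi(t)+\tfrac12\lambda_1(|\nu|^2-t^2).
\]
Thus $\Phi$ is majorized by a $C^2$ function which agrees with $\Phi$ at $y_1$
and whose Hessian is at most $(1+o(1))\lambda_1I$. The points
\[
p_1=p+(y_1',\gamma_1(y_1'))\quad\text{and}\quad q_1=q+\nabla\Psi(y_1)
\]
lie on $S$, and $x_1-p_1=(0,\nu(y_1))$. Since $y_1$ is a maximum point of $U$,
Taylor's formula gives
\begin{equation}\label{Eq:Contact}
u(x_1+y)\le u(x_1)+\scal y\xi+\tfrac12(1+o(1))\lambda_1|y|^2,\qquad|y|\le r/4,
\end{equation}
where
\[
\xi=q_1+\lambda_1\nabla(\tfrac12|\nu|^2)(y_1)
=q_1+\lambda_1(x_1-p_1)+o(\lambda_1t).
\]
By \eqref{Eq:Const} and Lemma \ref{Lemma:Profile} (1) we have
$p_1\succeq q_1$, and $\varphi$ is a profile of this pair. Moreover
$|p_1|\sim R_1$ and $|q_1|\sim R_2$.

\smallskip

\emph{Step 4. The distance $t$ is finite.}
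Suppose that $t$ is infinite. Then $\lambda_1t\sim\varphi(t)$. By Lemma
\ref{Lemma:Profile} (2) there are $t_1\sim t$ and $t_2\sim\lambda_1t$ with
$(p_1,t_1)\succeq(q_1,t_2)$. Let
\[
e=\st((x_1-p_1)/t),\qquad p_2=p_1+t_1e,\qquad q_2=q_1+t_2e.
\]
Since $e$ is standard, we have $(p_2,t_1)\succeq(q_2,t_2)$. Furthermore,
\[
|x_1-p_2|\ll t_1,\qquad|\xi-q_2|\ll t_2,\qquad t_1\ll r,\qquad t_2\le2\rho.
\]
By \eqref{Eq:Height2} and \eqref{Eq:Contact}, the points $x_1,p_2,q_2$ and the
radii $t_1,t_2$ form a configuration. All sets which were far remain far,
because $|p_2-p|\ll r$ and $t_1\ll r$. Hence the new configuration is maximal.
On the other hand, $e$ is a unit vector in $\{0\}\times\rr{n-k}$, and $S$ is a
graph which has infinitesimal slope over the ball $|b-p'|\le2r$. Therefore
$\dist(p_2,S)\sim t_1$. This contradicts \eqref{Eq:Dich}.

Consequently $t$ is finite, and so are $x_1-p_1$ and $\xi-q_1$. The points
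$x_1$, $p_1$ and $q_1$ then satisfy (1). They satisfy (2) by \eqref{Eq:Height}
and \eqref{Eq:Height2}, and (3) by \eqref{Eq:Contact}. Finally,
\eqref{Eq:Const} applied to characteristic functions shows that all the points
$p+(b,\gamma_1(b))$ are equivalent under $\equiv$. Since $r$ is infinite and
$D\gamma_1=o(1)$, property (4) holds with $v=(1,0,\dots,0)$.
\end{proof}

\section{Fischer decompositions and invertibility of anti-Wick
operators}\label{sec4}

In this section we combine Proposition \ref{Prop:Limit} and Theorem
\ref{Thm:Max} to obtain the mapping properties of $\Pi_M$. We then apply them
to anti-Wick operators.

\subsection{Continuity of the projections}

\begin{thm}\label{Thm:Main}
Let $M\subseteq\cA_0^m$ be a submodule. Then the following holds:
\begin{enumerate}
\item $A^m=MA\oplus N_M$. The projection onto $MA$ along $N_M$ is the unique
continuous extension of $\Pi_M$ to $A^m$;
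\item this projection restricts to continuous operators on $V^m$ and $(V')^m$
for every admissible $V$;
\item if $1<\theta\le2$ and $g\in(A^2)^m$, then
$\tau_\theta(\Pi_Mg)\le\tau_\theta(g)$.
\end{enumerate}
\end{thm}

Let $(\mathrm U_d)$ be the statement that $MA\cap N_M=\{0\}$ for every $m$ and
every submodule $M$ of $\mathbf C[z_1,\dots,z_d]^m$. The main part of the
proof is the following lemma.

\begin{lemma}\label{Lemma:Growth}
Suppose that $(\mathrm U_{d-1})$ holds. Let $M\subseteq\cA_0^m$ be a
submodule, $g\in(A^2)^m$ and $f=\Pi_Mg$. Then
$\tau_\theta(f)\le\tau_\theta(g)$ for $1<\theta\le2$. If $\tau_1(g)<\infty$,
then $\tau_1(f)<\infty$.
\end{lemma}

\begin{proof}
Suppose that the assertion fails for some $\theta\in[1,2]$, and choose $\tau$
with $\tau_\theta(g)<\tau<\tau_\theta(f)$. Since $f\in(A^2)^m$, we have
$|f(z)|e^{-|z|^2/2}\to0$ at infinity. Hence Theorem \ref{Thm:Max} applies to
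$u=\log^+|f|$ on $\rr{2d}$. Let $x$, $p$, $q$ and $v$ be as in that theorem,
and put
\[
c=e^{(x-p,q)}/|f(x)|,\qquad F(z)=cf(p+z)e^{-(z,q)}.
\]
By (1) and (3) in the theorem, $F$ is finite at finite points. Since
$|F(x-p)|=1$, the entire function $F_0=\st F$ is not zero. For finite $z$ we
have
\[
\log|cg(p+z)e^{-(z,q)}|
\le(\tau_\theta(g)+o(1))|p|^\theta+|x-p-z|\,|q|-u(x),
\]
and the right-hand side is negative and infinite by (2) in the theorem.
Proposition \ref{Prop:Limit} now gives $F_0\in M_pA\cap N_{M_p}$.

By (4) in the theorem and Lemma \ref{Lemma:Loc}, $M_p$ is invariant under
translation by $tv$ for all real $t$. Unitary changes of variables respect the
map $P\mapsto P^*(\partial)$, so we may assume that $v$ is parallel to the
$z_d$-axis. Then $\partial_dM_p\subseteq M_p$. If
$\sum_{j\le l}z_d^jP_j(z_1,\dots,z_{d-1})$ belongs to $M_p$, then applying
$\partial_d^l$ gives $P_l\in M_p$, and by induction all $P_j$ belong to $M_p$.
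Thus $M_p$ is generated by a submodule $M_0$ of
$\mathbf C[z_1,\dots,z_{d-1}]^m$. For each fixed $z_d$, the function
$F_0(\,\cdot\,,z_d)$ belongs to $M_0A\cap N_{M_0}$ in $d-1$ variables. By
$(\mathrm U_{d-1})$ we get $F_0=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
We first prove $(\mathrm U_d)$ by induction. The statement $(\mathrm U_0)$
says that a subspace of $\cc m$ meets its orthogonal complement only at the
origin. Suppose that $(\mathrm U_{d-1})$ holds. Let $P_1,\dots,P_l$ generate
$M$, and suppose that $F=\sum Q_jP_j\in N_M$, where $Q_j\in A$.

Let $g\in\cA_0^m$. By Lemma \ref{Lemma:Growth}, \eqref{Eq:HilbertDec} and
Proposition \ref{Prop:Classical} (2),
\[
g=\sum g_jP_j+h,\qquad g_j\in\cA_{\flat_1},\quad h\in\cA_{\flat_1}^m\cap N_M.
\]
The duality between $A$ and $\cA_{\flat_1}$ gives
\[
(F,g)_{A^2}=\sum(P_j^*(\partial)F,g_j)_{A^2}
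+\sum(Q_j,P_j^*(\partial)h)_{A^2}=0.
\]
Hence $F=0$. This proves $(\mathrm U_d)$ for all $d$, and (3) follows from
Lemma \ref{Lemma:Growth}.

By that lemma and \eqref{Eq:Types}, $\Pi_M$ maps $V^m$ into itself when $V$ is
admissible and $s\le\frac12$. It is continuous there by the closed graph
theorem.

Next let $s>\frac12$, and let $E_k$ be the projection onto the homogeneous
polynomials of degree $k$. The continuity on $\cA_{0,1/2}^m$ gives $C,r>0$
such that
\[
\|E_k\Pi_Mg\|_{A^2}\le Ce^{rl-k}\|g\|_{A^2}\quad\text{when }\deg g\le l.
\]
We split a general $g\in(A^2)^m$ at the degree $k/(2r)$, and get
\[
\|E_k\Pi_Mg\|_{A^2}\le Ce^{-k/2}\|g\|_{A^2}+\sum_{l>k/(2r)}\|E_lg\|_{A^2}.
\]
Hence $\Pi_M$ preserves $\cA_s^m$ and $\cA_{0,s}^m$, and again it is
continuous there.

Since $\Pi_M$ is self-adjoint on $(A^2)^m$, it extends by duality to
continuous operators on all the spaces $(V')^m$, including $A^m$. The
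extensions are unique and compatible, because polynomials are dense. As $MA$
and $N_M$ are closed, \eqref{Eq:HilbertDec} extends to every $g\in A^m$.
Together with $(\mathrm U_d)$ this gives (1) and (2).
\end{proof}

\begin{rem}
By the characterizations in \cite[Sections 2 and 4]{To2}, Theorem
\ref{Thm:Main} shows that the entries of the kernel of $\Pi_M$ belong to both
of Toft's classes $\mathcal B_s$ and $\mathcal B_s^\star$ when $s\ge\flat_1$.
The same holds for the Wick symbol when $\flat_1\le s<\frac12$.
\end{rem}

\subsection{Invertibility of anti-Wick operators}

A polynomial in $(z,\overline w)$ is positive semi-definite as a kernel
exactly when it has the form
\begin{equation}\label{Eq:PosSymb}
a(z,w)=\sum_{l=1}^mP_l(z)\overline{P_l(w)},\qquad
P=(P_1,\dots,P_m)\in\cA_0^m.
\end{equation}
Then $\opaw(a)$ is the differential operator $F\mapsto P^*(\partial)(FP)$. The
case $m=1$ and $V'=A$ of the next result is Shapiro's conjecture.

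\begin{thm}\label{Thm:AntiWick}
Let $a\neq0$ be given by \eqref{Eq:PosSymb}, and let $V$ be admissible. Then
$\opaw(a)$ is a homeomorphism on $V$ and on $V'$. In particular it is a
homeomorphism on the space of entire functions.
\end{thm}

\begin{proof}
Let $M=\cA_0P$, and let $W$ be $V$ or $V'$. If $\opaw(a)F=0$, then
$FP\in MA\cap N_M$. Hence $F=0$ by Theorem \ref{Thm:Main}.

Define $L:A^m\to A$ by $\Pi_Mg=(Lg)P$. We recall the elementary division
estimate
\[
|F(z)|\le C\ep^{-\deg P}\sup_{|y|\le\ep}|F(z+y)P(z+y)|,\qquad F\in A,\ \ep>0.
\]
It follows from Jensen's inequality on a complex line in a direction where the
top degree part of $P$ does not vanish. We take $\ep=(1+|z|)^{-N}$ with $N$
large. By the descriptions in Subsection \ref{subsec1.1} and Theorem
\ref{Thm:Main}, $L$ maps $V^m$ to $V$ and $(V')^m$ to $V'$. These maps are
continuous by the closed graph theorem.

Let $L^*:W\to W^m$ be the adjoint of $L:(W')^m\to W'$. Since $L(FP)=F$, the
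operator $P^*(\partial)L^*$ is the identity on $W$. We also have
$P^*(\partial)\Pi_M=P^*(\partial)$. Therefore
\[
\opaw(a)LL^*=P^*(\partial)\Pi_ML^*=I.
\]
Thus $LL^*$ is a continuous inverse of $\opaw(a)$ on $W$.
\end{proof}

\begin{rem}
The ranges of $s$ in Theorems \ref{Thm:Main} and \ref{Thm:AntiWick} are sharp.
Let $P=z_1-1$ and $M=\cA_0P$. Then
\[
\Pi_M1=1-e^{z_1-1}\quad\text{and}\quad
\opaw(a)^{-1}1=\frac{e^{z_1-1}-1}{z_1-1}.
\]
These functions lie outside $\cA_{0,\flat_1}$, which contains $\cA_s$ for
$s<\flat_1$ and $\cA_{0,s}$ for $s\le\flat_1$. Hence both theorems fail in all
those spaces, and by duality in their duals.

Nor can \eqref{Eq:PosSymb} be weakened to $a(z,z)\ge0$. If $d=1$ and
$a(z,w)=(z+\overline w)^2$, then $\opaw(a)=(z+\partial)^2+1$, which has a
two-dimensional null space in $A$.
\end{rem}

\section{Estimates of Wick symbols, and applications to essential
normality}\label{sec5}

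In this section we apply the uniqueness part of Theorem \ref{Thm:Main} to the
localizations of $M$. This gives uniform estimates for the Wick symbol of
$\Pi_M$, from which the Arveson--Douglas conjecture follows.

\subsection{The Wick symbol of the projection}

The matrix-valued kernel and the Wick symbol of $\Pi_M$ are given by
\[
K_M(z,w)v=\Pi_M(e^{(\,\cdot\,,w)}v)(z),\quad v\in\cc m,\qquad
a_M(z,w)=e^{-(z,w)}K_M(z,w).
\]

\begin{thm}\label{Thm:Wick}
Let $M\subseteq\cA_0^m$ be a submodule. For every $N>0$ there is a constant
$C_N$ such that
\begin{equation}\label{Eq:Kernel}
|K_M(z,w)|\le C_Ne^{\frac12(|z|^2+|w|^2)-N|z-w|},\qquad z,w\in\cc d.
\end{equation}
Equivalently, $a_M$ satisfies \eqref{Eq:IntroWick}.
\end{thm}

\begin{proof}
Let $\omega$ be a bounded real function on $\cc d$ with Lipschitz constant at
most $N$, and put
\[
\|g\|_\omega=\sup_z|g(z)|e^{\omega(z)-\frac12|z|^2}.
\]
This is finite for $g\in(A^2)^m$. We claim that
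\begin{equation}\label{Eq:Apriori}
\|\Pi_Mg\|_\omega\le C\|g\|_\omega,\qquad g\in(A^2)^m,
\end{equation}
with $C$ independent of $\omega$.

If not, then by transfer there are internal $\omega$ and $g$ such that
$f=\Pi_Mg$ satisfies $\|f\|_\omega=1$, while $\|g\|_\omega=o(1)$. Choose
$p\in\hc d$ with $|f(p)|e^{\omega(p)-|p|^2/2}\ge\frac12$, and let
$c=1/|f(p)|$. For $h=f$ and for $h=g$ we have
\[
|ch(p+z)e^{-(z,p)}|\le2\|h\|_\omega e^{\frac12|z|^2+N|z|}.
\]
Proposition \ref{Prop:Limit} with $q=p$ gives a function
$F_0\in M_pA\cap N_{M_p}$ with $|F_0(0)|=1$. This contradicts Theorem
\ref{Thm:Main} for the module $M_p$, and \eqref{Eq:Apriori} follows.

Now let $g=e^{(\,\cdot\,,w)}v$ with $|v|=1$, and let
$\omega(z)=\min(N|z-w|,k)$. Then $\|g\|_\omega\le e^{(|w|^2+N^2)/2}$. We
obtain \eqref{Eq:Kernel} from \eqref{Eq:Apriori} by letting $k\to\infty$.
\end{proof}

\begin{cor}\label{Cor:Comm}
For every submodule $M\subseteq\cA_0^m$, the commutators
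$[\partial_j,\Pi_M]$ extend from $\cA_0^m$ to bounded operators $C_j$ on
$(A^2)^m$.
\end{cor}

\begin{proof}
Since $K_M$ is conjugate analytic in $w$, an integration by parts gives
\[
[\partial_j,\Pi_M]g(z)=\int_{\cc d}(\partial_{z_j}-\overline w_j)K_M(z,w)\,
g(w)\,d\mu(w),\qquad g\in\cA_0^m.
\]
Apply Cauchy's inequality to $y\mapsto K_M(z+y,w)e^{-(y,z)}$ on $|y|\le1$.
This shows that $(\partial_{z_j}-\overline z_j)K_M$ satisfies estimates of the
form \eqref{Eq:Kernel} for every $N$. So does
$(\overline z_j-\overline w_j)K_M$. Hence $e^{-|z|^2/2}|[\partial_j,\Pi_M]g|$
is bounded by a constant times the convolution of $e^{-|z|^2/2}|g|$ with
$e^{-|z|}$. The result follows from Young's inequality.
\end{proof}

\subsection{The Arveson--Douglas conjecture}

For $\kappa>0$, let $\mathcal H_\kappa$ be the Hilbert space of analytic
functions on the unit ball of $\cc d$ with reproducing kernel
$(1-(z,w))^{-\kappa}$. The values $\kappa=1$, $d$ and $d+1$ give the
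Drury--Arveson, Hardy and Bergman spaces. Let $S_j$ be multiplication by $z_j$
on $\mathcal H_\kappa^m$. A submodule of $\cA_0^m$ is \emph{graded} if it
contains the homogeneous parts of its elements.

\begin{thm}\label{Thm:AD}
Let $M\subseteq\cA_0^m$ be a graded submodule, and let $d_M$ be the Krull
dimension of $\cA_0^m/M$. Let $R_j$ be the restriction of $S_j$ to the closure
of $M$ in $\mathcal H_\kappa^m$, and let $T_j$ be the compression of $S_j$ to
$M^\perp$. Then the following holds:
\begin{enumerate}
\item $[R_j^*,R_k]$ and $[T_j^*,T_k]$ preserve degrees, and their norms on the
homogeneous elements of degree $n$ are at most $C/(n+1)$, with $C$ independent
of $n$;
\item $[R_j^*,R_k]\in\mathcal I_p$ for $p>d$, and
$[T_j^*,T_k]\in\mathcal I_p$ for $p>d_M$.
\end{enumerate}
\end{thm}

\begin{proof}
On homogeneous polynomials of degree $n$, the scalar product of
$\mathcal H_\kappa$ equals that of $A^2$ divided by
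$\kappa(\kappa+1)\cdots(\kappa+n-1)$. By rescaling each degree we therefore
get a unitary map from $\mathcal H_\kappa^m$ to $(A^2)^m$. Since $M$ is
graded, this map carries the projection onto the closure of $M$ to
$\Pi=\Pi_M$. Let $\Lambda$ be multiplication by $(n+\kappa)^{-1/2}$ in degree
$n$. Then $\Lambda$ commutes with $\Pi$, and after the identification we have
\[
S_j=z_j\Lambda,\qquad S_j^*=\Lambda\partial_j,\qquad[S_j^*,\Pi]=\Lambda C_j,
\]
with $C_j$ as in Corollary \ref{Cor:Comm}.

Let $\Pi^\perp=I-\Pi$ and $X_j=\Pi^\perp S_j^*\Pi=\Pi^\perp\Lambda C_j$. Then
$X_j$ lowers the degree by one, and its norm in degree $n$ is
$O((n+1)^{-1/2})$. Since $\Pi^\perp S_j\Pi=0$, we have
\begin{align*}
[R_j^*,R_k]&=\Pi[S_j^*,S_k]\Pi+X_k^*X_j,\\
[T_j^*,T_k]&=\Pi^\perp[S_j^*,S_k]\Pi^\perp-X_jX_k^*.
\end{align*}
In degree $n\ge1$,
\[
[S_j^*,S_k]=\frac{\delta_{jk}}{n+\kappa}
-\frac{z_k\partial_j}{(n+\kappa)(n+\kappa-1)},
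\]
and $z_k\partial_j$ has norm at most $n$ there. This proves (1).

The homogeneous part of degree $n$ of $M$ has dimension $O(n^{d-1})$. By
Hilbert's theorem, the corresponding part of $M^\perp$ has dimension
$O(n^{d_M-1})$. Hence (2) follows from (1).
\end{proof}

\appendix

\section{Semi-algebraic functions far from sets of lower
dimension}\label{App:A}

In this appendix we prove the regularity statement used in Step 2 of the proof
of Theorem \ref{Thm:Max}. Results of this kind are familiar from
stratification theory (cf.\ \cite{Ha}), and we include direct proofs.

\begin{lemma}\label{Lemma:Const}
Let $p\in\hr k$ and $r\in{}^*(0,\infty)$. Suppose that $\dist(p,Z)\gg r$ for
every semi-algebraic $Z\subseteq\rr k$ of dimension less than $k$. Then
$h(p+ry)\sim h(p)$ for every semi-algebraic function $h$ and every finite $y$.
\end{lemma}

\begin{proof}
First let $h\neq0$ be a polynomial. Divide the polynomial $y\mapsto h(p+ry)$
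by its largest coefficient, and let $h_0\neq0$ be the standard part of the
result. Suppose that $h_0$ is not constant. Then some $\partial^\alpha h_0$
has degree one, and hence changes sign. It follows that the non-zero
polynomial $\partial^\alpha h$ vanishes at $p+ry$ for some finite $y$, which
contradicts the hypothesis. Thus $h_0$ is constant, and the assertion holds
for $h$.

A general $h$ is continuous and has locally constant sign outside a closed
semi-algebraic set of dimension less than $k$. Hence it is continuous and of
constant sign on each ball $\{p+ry\,;\ |y|\le N\}$, $N\in\mathbf N$. We may
therefore assume that $h(p)\neq0$. There is an identity $\sum c_jh^j=0$ with
polynomials $c_j$ which are not all zero. By the first part of the proof,
$\zeta(y)=h(p+ry)/h(p)$ satisfies
\[
\sum(b_j+o(1))\zeta(y)^j=0
\]
for finite $y$, where the $b_j$ are real numbers which are independent of $y$
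and not all zero. Hence $\zeta$ takes only finitely many standard values at
finite points. Since $\zeta(0)=1$, the intermediate value theorem gives
$\zeta(y)=1+o(1)$.
\end{proof}

\begin{lemma}\label{Lemma:Graph}
Let $p\in\hr n$ belong to a semi-algebraic set of dimension $k\ge1$, and let
$r\in{}^*(0,\infty)$. Suppose that $\dist(p,Z)\gg r$ for every semi-algebraic
$Z\subseteq\rr n$ of dimension less than $k$.

Then, after a standard orthogonal change of coordinates, there is a
semi-algebraic $C^2$ map $\Gamma$ from an open set $\Omega\subseteq\rr k$ to
$\rr{n-k}$ with the following property. Whenever $(q,\rho)\equiv(p,r)$, the
point $q$ lies on the graph of $\Gamma$, and for $b=q'+\rho y$ with $y$ finite
we have
\[
b\in\Omega,\quad D\Gamma(b)=o(1),\quad D^2\Gamma(b)=o(1/\rho),\quad
h(b,\Gamma(b))\sim h(q)
\]
for every semi-algebraic function $h$.
\end{lemma}

\begin{proof}
The point $p$ lies in no set of dimension less than $k$. Hence the given set
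is a $C^2$ manifold of dimension $k$ at $p$. Choose coordinates such that the
standard part of its tangent space at $p$ is $\rr k\times\{0\}$. By cell
decomposition, $p$ lies on a part $S$ of the set which is the graph of a
semi-algebraic $C^2$ map $\Gamma$ on an open set $\Omega$. We have
$D\Gamma(p')=o(1)$, and by shrinking $\Omega$ we may assume that
$\|D\Gamma\|<1$ on $\Omega$.

Let $Z\subseteq\rr k$ be semi-algebraic of dimension less than $k$. We claim
that $\dist(p',Z)\gg r$. We may assume that $Z$ is closed and nonempty, and
that it contains $\partial\Omega$. Let $b$ be a point of $Z$ nearest to $p'$.
The segment from $p'$ to $b$ lies in $\Omega$, except possibly for $b$, and
$\Gamma$ has Lipschitz constant at most $1$ on it. Hence
$Y=\overline S\cap(Z\times\rr{n-k})$ contains a point within distance
$2|b-p'|$ of $p$. But $Y$ is contained in the union of
$\overline S\setminus S$ and the graph of $\Gamma$ over $Z\cap\Omega$. Thus
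$\dim Y<k$, and the claim follows.

The claim, and the relations $p\in S$ and $D\Gamma(p')=o(1)$, carry over from
$(p,r)$ to $(q,\rho)$. Hence $q'+\rho y\in\Omega$ for finite $y$, and Lemma
\ref{Lemma:Const} applies at $(q',\rho)$. We apply it to
$h(\,\cdot\,,\Gamma(\,\cdot\,))$ and to the entries of $D\Gamma$ and
$D^2\Gamma$, all extended by zero outside $\Omega$. This gives the assertions
on $h$ and $D\Gamma$. By the mean value theorem it also gives
\[
\rho\,\partial_i\partial_j\Gamma_l(q'+\rho y)\sim
\partial_j\Gamma_l(q'+\rho e_i)-\partial_j\Gamma_l(q')=o(1),
\]
where $e_i$ is the $i$th unit vector. This is the assertion on $D^2\Gamma$.
\end{proof}

\end{document}
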